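\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\CP}{\mathbb CP}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\cm}{cm}

\title[Disk potentials of aspherical Lagrangians]{Non-commutative disk potentials and aspherical Lagrangians in Fano manifolds}
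\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed aspherical spin monotone Lagrangian in $\CP^n$ is finitely covered by a topological torus, and that any two such Lagrangians intersect. In particular, no monotone torus in $\CP^n$ is displaceable. The same holds in toric Fano manifolds, Grassmannians, Fano complete intersections in projective space, and all Fano threefolds. It follows that an orientable component of a smooth real Fano threefold is either Euclidean or a connected sum of spherical space forms and copies of $S^1\times S^2$.

The proofs use a flat section of the quantum connection, built from disk counts with coefficients in a group ring. They require no critical point of the disk potential and no nonvanishing of Floer cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

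Givental's work on projective space~\cite{Gi1} shows how much curve counting can be stored in one solution of a linear differential equation. For a Fano manifold $X$, quantum multiplication by $c_1$ defines the quantum connection. A distinguished flat section gives a power series $G_X$, the quantum period. For $X=\CP^n$,
\[
 G_X(q)=\sum_{d\ge0}\frac{q^{(n+1)d}}{(d!)^{n+1}} .
\]
This is the constant term of $e^{qW}$ for $W=z_1+\dots+z_n+(z_1\cdots z_n)^{-1}$, and $W$ counts Maslov two disks on the Clifford torus~\cite{CO}.

Open Gromov--Witten theory relates disk counts to the quantum connection in general. Solomon and Tukachinsky~\cite{ST} obtain the open WDVV equations from the flatness of a relative quantum connection. Kosloff~\cite{Kos} extends this to families of bounding cochains over non-commutative rings. There the curvature is a central element, and disk counts are taken modulo commutators. If the curvature is stationary along the family, he obtains a character of a subalgebra of quantum cohomology, and Floer cohomology is nonzero. If its derivative is invertible, Floer cohomology vanishes.

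We ask what flatness says about the Lagrangian itself when nothing is known about critical points. Our non-commutative family is the family of all local systems. Its curvature is a central element of the group ring, and the coefficient of the identity is a trace. Let $L$ be a closed aspherical spin monotone Lagrangian in $\CP^n$, or in any of the Fano manifolds of Proposition~\ref{prop:examples}. Our two main results are:
\begin{itemize}
\item $\pi_1(L)$ contains $\Z^n$ as a subgroup of finite index (Theorem~\ref{thm:topology});
\item $L$ meets every other such Lagrangian (Theorem~\ref{thm:intersection}).
\end{itemize}
Both come from one feature of the quantum connection: the minimal differential equation of $G_X$ has a solution containing $(\log q)^n$. A potential in fewer than $n$ variables cannot produce this solution. For two disjoint Lagrangians, holomorphic annuli force it to pair to zero with the distinguished flat section, which is impossible.

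The main geometric difficulty is that disk bubbling changes the boundary loop of a disk, so the natural chain complex is that of a loop space. We replace a contractible boundary loop by its barycenter in the universal cover. A bubble occupies no time in the loop. The barycenter therefore sees only its position and homotopy class, and all structure equations take place in finite-dimensional manifolds. Classical transversality suffices.

The closest earlier restrictions on topology produce one element of $\pi_1(L)$ with centralizer of finite index. They are due to Fukaya~\cite{Fu} for aspherical Lagrangians in $\C^n$ and $\CP^n$; see also Irie~\cite{Ir}, Damian~\cite{Da}, Evans--K\k{e}dra~\cite{EK}, Schatz~\cite{Sch} and Li~\cite{Li}. We obtain $n$ independent elements. For tori, the equality between the period of the potential and the quantum period is Tonkonog's theorem~\cite{To}, which builds on Cieliebak--Mohnke~\cite{CM}. Our flatness argument is related to the eigenvalue theorem of Auroux, Kontsevich and Seidel~\cite{Au,Sh} and to the compatibility of open--closed maps with connections~\cite{Hu}.

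Monotone tori are abundant~\cite{ChS,Vi}. The usual proof that one is non-displaceable finds a critical point of its potential, and so depends on a computation for that torus. Our annulus relation is a rotation-invariant form of the Cardy relation~\cite{Ab,AFOOO}. Unlike the relation on Floer cohomology, it has content when there are no critical points.

Section~\ref{sec:disks} constructs the chains of disks, and Section~\ref{sec:flat} assembles them into a flat section. Section~\ref{sec:log} studies the quantum differential equation. The two main theorems are proved in Sections~\ref{sec:topology} and~\ref{sec:annuli}. Appendix~\ref{app:chains} describes our chain complex. Appendix~\ref{app:moduli} treats transversality and boundary strata.

\subsection{Geometric setting and notation}

\subsubsection{Lagrangians}
Let $(X,\omega)$ be a closed simply connected symplectic manifold of dimension $2n$ with $[\omega]=c_1:=c_1(TX)$. Any Fano manifold with an anticanonical K\"ahler form is an example. Unless stated otherwise, a Lagrangian $L\subset X$ is closed, connected, oriented, spin and monotone. Monotone means that $\omega=\mu/2$ on $\pi_2(X,L)$, where $\mu$ is the Maslov index. Disks therefore have integral area.

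We say that $L$ \emph{dominates} a closed connected oriented $n$-manifold $Y$ if there is a map $h:L\to Y$ of nonzero degree. We call $L$ \emph{essential} if it dominates an aspherical manifold. Aspherical Lagrangians are essential. After replacing $Y$ by a finite cover, we may assume that $h$ is surjective on fundamental groups.

\subsubsection{The disk potential}
Fix a generic compatible almost complex structure $J_L$ and a generic point $x\in L$. Counting Maslov two disks through $x$ according to their boundary classes gives $\m\in\Z[\pi_1(L,x)]$. For $h$ as above, put $G=\pi_1(Y)$ and
\[
 W=h_*\m=\sum_{g\in G}n_g\,g\in\Z[G].
\]
We write $\tr$ for the coefficient of the identity in $\C[G]$. For Laurent polynomials this is the constant term, written $\ct$.

\subsubsection{The quantum period}
Let $H=H^{\mathrm{even}}(X;\C)$, with Poincar\'e pairing $\langle\cdot,\cdot\rangle$. We identify homology and cohomology by duality. In the small quantum product $\star$, a class $A$ has weight $q^{c_1(A)}$. For $u=\pm1$, consider
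\begin{equation}\label{eq:qde}
 u\,q\partial_q\Psi=c_1\star\Psi .
\end{equation}
Since $c_1\smile$ is nilpotent, the solutions are $\Psi=F_u(q)\,q^{uc_1}a$ with $a\in H$, where $F_u$ is holomorphic and $F_u(0)=1$. Put $J_u=F_u(q)\,\pt$, abbreviated $J_\pm$. It is the unique power series solution with constant term $\pt$. The quantum period is
\[
 G_X=\langle J_+,1\rangle .
\]
This agrees with the usual definition by descendant invariants~\cite{Gi1,CCGK}.

Let $\cP$ be a differential operator over $\C(q)$ of least order that annihilates $G_X$. Its solutions are polynomials in $\log q$ with holomorphic coefficients, of degree at most $n$; see Lemma~\ref{lm:V}.

\begin{dfn}
The \emph{logarithmic degree} $\ell(X)$ is the largest degree in $\log q$ of a solution of $\cP$. We say that $X$ has \emph{maximal period} if $\ell(X)=n$.
\end{dfn}

\subsection{Results}

\subsubsection{The trace of the potential}
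The first statement is the link between disks and spheres. For tori it is due to Tonkonog.

\begin{thm}[Trace formula]\label{thm:trace}
Let $h:L\to Y$ be a map of nonzero degree to a closed aspherical manifold, surjective on $\pi_1$. Then $\tr e^{qW}=G_X(q)$.
\end{thm}

We prove a vector-valued form, Proposition~\ref{prop:flat}, which is needed for the intersection theorem.

\subsubsection{Topology}

\begin{thm}[Aspherical Lagrangians are virtually tori]\label{thm:topology}
Suppose that $X$ has maximal period and $L$ dominates a closed aspherical manifold $Y$. Then $\pi_1(Y)$ contains $\Z^n$ as a subgroup of finite index. In particular, every aspherical Lagrangian in $X$ is homeomorphic to a Euclidean space form.
\end{thm}

\begin{cor}[Fano threefolds]\label{cor:threefolds}
Let $L$ be a closed connected orientable monotone Lagrangian in a Fano threefold. For example, $L$ may be an orientable component of the real locus of a smooth real Fano threefold. Then $L$ is a Euclidean space form or a connected sum of spherical space forms and copies of $S^1\times S^2$.
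\end{cor}

The topology of real uniruled threefolds was studied by Koll\'ar~\cite{Kol}. Viterbo excluded hyperbolic components, see~\cite{EGH}, and Mangolte--Welschinger~\cite{MW} obstructed Sol torus bundles. For orientable components of Fano threefolds, the corollary also excludes the geometries $\mathbb H^2\times\R$, $\widetilde{SL}_2$ and Nil.

Monotonicity cannot be dropped. For every closed orientable surface $\Sigma$, the product $S^1\times\Sigma$ is a Lagrangian in a Darboux ball~\cite{ALP}. Orientability cannot be dropped either, as the product of $\CP^1$ with a suitable real cubic surface shows.

\subsubsection{Intersections}

\begin{thm}[Intersection theorem]\label{thm:intersection}
Suppose that $X$ has maximal period. Then any two essential Lagrangians in $X$ intersect. In particular, any two monotone Lagrangian tori intersect, and none can be displaced from itself by a symplectomorphism.
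\end{thm}

Some assumption on topology is needed, since Oakley and Usher~\cite{OU} found displaceable monotone Lagrangians in quadrics and projective spaces.

\subsubsection{Manifolds with maximal period}

\begin{prop}\label{prop:examples}
Suppose that $G_X=e^{cq}\ct e^{qf}$, where $c\in\R$ and $f$ is a Laurent polynomial in $n$ variables with nonnegative coefficients. Suppose that the origin is an interior point of the Newton polytope of $f$. Then $X$ has maximal period. This applies to toric Fano manifolds, Fano complete intersections in projective space, Grassmannians, all Fano threefolds, and products of these.
\end{prop}

\subsection{Directions for future research}

\subsubsection{General Fano manifolds}
We do not know whether every Fano manifold has maximal period. Without this hypothesis, our proof shows only that $\pi_1(Y)$ virtually has a central subgroup $\Z^k$ with $k\ge\ell(X)$.

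\subsubsection{Intersection numbers}
Theorem~\ref{thm:intersection} does not assert that the potential has a critical point, and it gives no lower bound beyond one intersection point. Do two transverse monotone tori in $\CP^n$ always meet in at least $2^n$ points?

\section{Disks and barycenters}\label{sec:disks}

Fix a smooth map $h:L\to Y$ as in Theorem~\ref{thm:trace}. The group $G$ is torsion-free, and the universal cover $\widetilde Y$ is contractible. Put $\bS=\R/\Z$.

We use the chain complex $P_*$ of Appendix~\ref{app:chains}. In this complex, a chain whose image has dimension smaller than its degree is zero, and precomposing with a map of degree $m$ multiplies a chain by $m$. If a circle acts on a manifold, the \emph{sweep} of a chain $x$ is the image of $\bS\times x$. For a circle bundle $\pi$, the preimage $\pi^{-1}x$ is oriented with the fiber first.

\subsection{Coefficients}

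\begin{lm}\label{lm:central}
The elements $\m$ and $W$ are central. The subgroup $\Delta\subset G$ generated by the support of $W$ is normal and free abelian of finite rank.
\end{lm}

\begin{proof}
Consider the space of Maslov two disks with one boundary marked point. Its evaluation map to $L$ is proper away from a set of codimension two, namely the points lying on spheres of Chern number one~\cite{Sh}. Pull this map back to the universal cover of $L$. The source splits according to the deck transformation $g$ that carries the start of the lifted boundary to its end. The coefficient of $g$ in $\m$ is the degree on the corresponding piece. Deck transformations preserve orientations and permute the pieces by conjugation. So $\m$ is central, and so is $W$, since $h$ is surjective on $\pi_1$.

The support of $W$ is finite and invariant under conjugation. Hence $\Delta$ is normal and finitely generated, and its center has finite index. By Schur's theorem its commutator subgroup is finite, and therefore trivial.
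\end{proof}

\subsection{Barycenters}

\begin{dfn}
A \emph{barycenter} is a $G$-equivariant map $b$ from compactly supported probability measures on $\widetilde Y$ to $\widetilde Y$ with the following property. On measures $\nu$ supported in any fixed compact set, $b(\nu)$ is a smooth function of finitely many integrals $\int\varphi_i\,d\nu$ of smooth functions.
\end{dfn}

If $Y$ is Euclidean, the ordinary center of mass is a barycenter.

\begin{lm}
Barycenters exist.
\end{lm}

\begin{proof}
Let $E$ be the simplicial complex whose simplices are the finite subsets of $G$. The action of $G$ on $E$ is free because $G$ is torsion-free. Since $\widetilde Y$ is contractible, induction over skeleta gives an equivariant map $E\to\widetilde Y$ that is smooth on each closed simplex. Choose a compactly supported smooth $\varphi\ge0$ with $\sum_g\varphi(g^{-1}y)=1$. Send $\nu$ to the point of $E$ with barycentric coordinates $\int\varphi(g^{-1}y)\,d\nu(y)$, and compose.
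\end{proof}

Fix a barycenter $b$. Its restriction to Dirac measures is an equivariant self-map of $\widetilde Y$, so it induces a map homotopic to the identity of $Y$.

\subsection{Disks with jumps}

Choose a generic path $J_s$, $0\le s\le1$, of compatible almost complex structures. It equals a fixed generic $J_0$ near $s=0$ and $J_L$ near $s=1$. Let $\cD_j$ be the space of maps $v:(D,\partial D)\to(X,L)$ of area $j$ that are holomorphic for $J_{|w|}$, where $w$ is the coordinate on the unit disk $D$. We do not divide by automorphisms. For $j>0$ we omit the maps that are invariant under a nontrivial rotation.

Then $\cD_j$ is an oriented manifold of dimension $n+2j$, and $\cD_0=L$. The circle acts on it by $v_\tau(w)=v(e^{-2\pi i\tau}w)$. Write $\gamma_v(\sigma)=h(v(e^{2\pi i\sigma}))$ for the boundary loop in $Y$.

Let $\sigma=(\sigma_1,\dots,\sigma_k)\in\bS^k$. A \emph{system of jumps} for $(\sigma,v)$ is a choice of elements $g_i\in\pi_1(Y,\gamma_v(\sigma_i))$ in the support of $W$. We require that inserting each $g_i$ into $\gamma_v$ at time $\sigma_i$ gives a contractible loop. The weight of the system is $n_{g_1}\cdots n_{g_k}$. By Lemma~\ref{lm:central}, weights are independent of base points, and the order of insertion at equal times is irrelevant. Systems of jumps thus form a finite weighted covering of a union of components of $\bS^k\times\cD_j$.

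Lift the contractible loop to $\widetilde Y$, letting the inserted loops take no time. This gives a piecewise continuous map $\bS\to\widetilde Y$. Push forward Lebesgue measure, apply $b$, and project to $Y$. Together with $v(0)$, this defines a map from the weighted covering to $X\times Y$. For a polyhedral chain $x$ in $\bS^k$, let
\[
 \langle x,j\rangle\in P_*(X\times Y)
\]
be the image of the part of the covering over $x\times\cD_j$. It is unchanged by permuting the coordinates of $\bS^k$. So we regard $x$ as an element of the complex $K_k$ of coinvariants of polyhedral chains under the symmetric group. Put $\langle x,j\rangle=0$ for $j<0$.

We also need a lift to the unit circle bundle $\pi:S\to X$ of $\Lambda^nTX$. Fix a unitary connection, and write $R_\theta$, $\theta\in\bS$, for rotation of the fibers. The orientation of $L$ gives a section of $S$ over $L$. Transport it along the radii of $v$ to the center. The result is a loop of degree $j$ in the fiber over $v(0)$. Average a real lift of this loop over $[0,1]$ to obtain a point $e(v)$ of the fiber. Then
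\begin{equation}\label{eq:phase}
 e(v_\tau)=R_{-j\tau}\,e(v).
\end{equation}

Let $\widehat K_k$ be the coinvariants of polyhedral chains in $\bS_\theta\times\bS^k$, where $\bS_\theta$ is one more copy of $\bS$. Let $p:\widehat K_k\to K_k$ be the projection. For $y\in\widehat K_k$, define $\langle y,j\rangle^\wedge\in P_*(S\times Y)$ as before, with $v(0)$ replaced by
\[
 R_{\theta-\sigma_1-\dots-\sigma_k}\,e(v).
\]
Directly from the definitions,
\begin{equation}\label{eq:proj}
 \pi_*\langle y,j\rangle^\wedge=\langle py,j\rangle,
 \qquad
 \langle\bS_\theta\times x,j\rangle^\wedge=\pi^{-1}\langle x,j\rangle .
\end{equation}

\subsection{Structure equations}

Let $\epsilon x=\bS\times x$ add one jump at an arbitrary time. It maps $K_k$ to $K_{k+1}$ and $\widehat K_k$ to $\widehat K_{k+1}$. Let $\rho$ be the sweep by $\sigma_i\mapsto\sigma_i+\tau$ on $K_k$. On $\widehat K_k$, let $\rho_d$ be the sweep by $(\theta,\sigma_i)\mapsto(\theta+d\tau,\sigma_i+\tau)$. The operators $\partial$, $\epsilon$ and $\rho$ anticommute and square to zero. For $\epsilon^2$, this holds because a transposition reverses the orientation of $\bS^2$. The same is true with $\rho_d$ in place of $\rho$.

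For $A\in H_2(X;\Z)$ with $c_1(A)>0$, let $\cG_A$ be the pseudocycle in $X\times X$ of simple $J_0$-spheres of class $A$ with two marked points. Write $\cG_A\circ z$ for its fiber product with a chain $z$ over the first point, evaluated at the second. On homology, the divisor axiom gives
\begin{equation}\label{eq:divisor}
 c_1\star z=c_1\frown z+\sum_Ac_1(A)\,q^{c_1(A)}\,\cG_A\circ z .
\end{equation}

\begin{prop}[Structure equations]\label{prop:structure}
For $x\in K_k$ and $y\in\widehat K_k$,
\begin{gather}
 \langle\rho x,j\rangle=0,\qquad \langle\rho_{j+k}\,y,j\rangle^\wedge=0,\label{eq:rot}\\
 \partial\langle x,j\rangle=\langle\partial x,j\rangle+\langle\epsilon x,j-1\rangle,\label{eq:bd}\\
 \partial\langle y,j\rangle^\wedge=\langle\partial y,j\rangle^\wedge+\langle\epsilon y,j-1\rangle^\wedge
 +\sum_Ac_1(A)\,\pi^{-1}\bigl(\cG_A\circ\langle py,j-c_1(A)\rangle\bigr).\label{eq:bdhat}
\end{gather}
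\end{prop}

\begin{proof}
Rotating the disk and all the jumps together does not change the measure. So the map defining $\langle\rho x,j\rangle$ factors through the covering of $x\times\cD_j$, which has smaller dimension. By~\eqref{eq:phase}, the same argument applies to $\rho_{j+k}$. This proves~\eqref{eq:rot}.

We show in Appendix~\ref{app:moduli} that, apart from the boundary of $x$ or $y$, only two kinds of strata have image of codimension one.

The first consists of a disk in $\cD_{j-1}$ with a Maslov two bubble at some time $\sigma_0$. In the limit the bubble takes no time. It therefore affects the measure exactly as a jump by its boundary class $g$. It adds a step of height one at $\sigma_0$ to the real lift defining $e$, and so changes $e$ by $R_{-\sigma_0}$. Thus the maps to $X\times Y$ and $S\times Y$ factor through the projection that forgets the bubble and remembers $\sigma_0$ and $g$. This projection has degree $n_g$. The stratum contributes the terms containing $\epsilon$. Here we fix the overall sign convention for $\m$ by orienting the target of the projection as $\bS\times\cD_{j-1}$.

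The second occurs only in $S\times Y$. A simple sphere $\beta$ of class $A$ forms at the center, and the center lies on it. This stratum has codimension two and a complex gluing parameter $\lambda$. Near $w=0$, the glued map is approximately $\beta(w/\lambda)$. The sphere contributes $c_1(A)$ to the degree of the loop defining $e$. Turning $\lambda$ by an angle $2\pi\tau$ delays this contribution by $\tau$, so it changes $e$ by $R_{-c_1(A)\tau}$. Remove a small neighborhood of the stratum. The new boundary circles are oriented against $\arg\lambda$, so they cover the fibers of $\pi$ with degree $c_1(A)$. Shrinking the neighborhood gives the last term of~\eqref{eq:bdhat}.
\end{proof}

\section{The flat section}\label{sec:flat}

\subsection{Chains of jumps}

Fix $u=\pm1$. The following chains tell us where to put the jumps.

\begin{lm}\label{lm:Xi}
There are chains $\Xi_k\in K_k$, with only even-dimensional components, such that $\Xi_0$ is a point and
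\begin{equation}\label{eq:Xi}
 (\partial-u\rho)\,\Xi_k+\epsilon\,\Xi_{k-1}=0 .
\end{equation}
The zero-dimensional part of $\Xi_k$ has total weight $u^{-k}/k!$. For each $d\ge0$, there are even-dimensional chains $\widehat\Xi_k\in\widehat K_k$ with $p\,\widehat\Xi_k=\Xi_k$ and
\begin{equation}\label{eq:Xihat}
 (\partial-u\rho_d)\,\widehat\Xi_k+\epsilon\,\widehat\Xi_{k-1}=-ud\;\bS_\theta\times\Xi_k .
\end{equation}
Terms with index $-1$ are zero.
\end{lm}

\begin{proof}
For $k\ge1$, the homology of $K_k$ is the space of coinvariants of $\Lambda^*\C^k$. It is spanned by a point and the class $e_1$ of one coordinate circle. We have $\rho(\pt)=ke_1$ in homology. Filtering by dimension shows that the $\Z/2$-graded complex $(K_k,\partial-u\rho)$ is acyclic. By induction $\epsilon\,\Xi_{k-1}$ is closed in this complex, so $\Xi_k$ exists. If $w_k$ is the weight of its zero-dimensional part, the one-dimensional part of~\eqref{eq:Xi} gives $ukw_k=w_{k-1}$.

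For $k=0$, a point solves~\eqref{eq:Xihat}. For $k\ge1$, the operator $\rho_d$ acts on the homology of $\widehat K_k$ by exterior multiplication with $ke_1+d[\bS_\theta]$. So $(\widehat K_k,\partial-u\rho_d)$ is acyclic, and hence so is the kernel of the surjection $p$. Put
\[
 y=-ud\;\bS_\theta\times\Xi_k-\epsilon\,\widehat\Xi_{k-1}.
\]
Equation~\eqref{eq:Xi} and the inductive hypothesis show that $y$ is closed and that $py=(\partial-u\rho)\Xi_k$. Choose a lift $\Xi'$ of $\Xi_k$. Then $y-(\partial-u\rho_d)\Xi'$ is a cycle in $\ker p$. Adding a primitive of it to $\Xi'$ gives $\widehat\Xi_k$.
\end{proof}

\subsection{Flatness}

Define
\[
 N_d=\sum_{j+k=d}\langle\Xi_k,j\rangle,\qquad N=\sum_{d\ge0}q^dN_d .
\]
By \eqref{eq:rot}, \eqref{eq:bd} and~\eqref{eq:Xi}, each $N_d$ is a cycle. Let $[N]_Y\in H[[q]]$ be the coefficient of $[Y]$ in the K\"unneth decomposition of its class.

\begin{prop}[The flat section]\label{prop:flat}
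For every choice of barycenter, $[N]_Y=(\deg h)\,J_u$.
\end{prop}

\begin{proof}
Put $\widehat N_d=\sum_{j+k=d}\langle\widehat\Xi_k,j\rangle^\wedge$. By~\eqref{eq:proj}, $\pi_*\widehat N_d=N_d$. Proposition~\ref{prop:structure} and~\eqref{eq:Xihat} give
\[
 \partial\widehat N_d=\pi^{-1}(Z_d),\qquad
 Z_d=-ud\,N_d+\sum_Ac_1(A)\,\cG_A\circ N_{d-c_1(A)} .
\]
Subtract from $\widehat N_d$ the disk bundle over $Z_d$. The result is a cycle in the total space of $\Lambda^nTX$ over $X\times Y$, and it projects to $N_d$. Its intersection with the zero section is $-Z_d$. Hence $c_1\frown[N_d]=-[Z_d]$. By~\eqref{eq:divisor}, this says that $[N]$ solves~\eqref{eq:qde}.

The chain $N_0$ is the image of $L$ under the inclusion into $X$ and a map homotopic to $h$. Its $[Y]$-coefficient is $(\deg h)\,\pt$. The claim follows from the uniqueness of $J_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
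Take $u=1$. The coefficient of $\pt\otimes[Y]$ in $[N_d]$ comes from the $n$-dimensional part of $N_d$. This part consists of constant disks with $d$ jumps, placed according to the zero-dimensional part of $\Xi_d$. The systems of jumps form a covering of $L$ of total weight $\tr W^d$. Move all the jumps to the same time. The measure becomes a Dirac measure, so the map to $Y$ is homotopic to the covering followed by $h$. The coefficient is therefore $(\deg h)\tr(W^d)/d!$. Now apply Proposition~\ref{prop:flat}.
\end{proof}

\section{The logarithmic degree}\label{sec:log}

\subsection{The subconnection generated by the flat section}

Let $V\subset H\otimes\C(q)$ be the smallest $\C(q)$-subspace whose extension to $\C((q))$ contains $J_+$.

\begin{lm}\label{lm:V}
The solutions of $\cP$ are the functions $\langle\Psi,1\rangle$, where $\Psi$ solves~\eqref{eq:qde} for $u=1$ and takes values in $V$. If $X$ has maximal period, then some such $\Psi$ satisfies $\langle\Psi,J_-\rangle\ne0$.
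\end{lm}

\begin{proof}
For $a\in H\otimes\C(q)$, put $\nabla a=q\partial_qa+c_1\star a$. For every solution $\Psi$ we have $q\partial_q\langle\Psi,a\rangle=\langle\Psi,\nabla a\rangle$. The annihilator $V^\perp$ consists of those $a$ with $\langle J_+,a\rangle=0$, so it is preserved by $\nabla$. Thus $V$ is a subconnection.

Write $\cP=\sum_{i=0}^rp_i\,(q\partial_q)^i$. Then $\sum p_i\nabla^i1\in V^\perp$, so $\cP$ annihilates $\langle\Psi,1\rangle$ whenever $\Psi$ takes values in $V$. By minimality, $1,\nabla1,\dots,\nabla^{r-1}1$ are linearly independent modulo $V^\perp$. So these functions attain all initial conditions for $\cP$ at a generic point.

Now suppose that $\langle\Psi,1\rangle$ has degree $n$ in $\log q$, where $\Psi=F_+(q)\,q^{c_1}a$. Then $c_1^n\smile a\ne0$, so $a$ has a nonzero component in $H^0(X)$. Since $c_1\star$ is self-adjoint, $\langle\Psi,J_-\rangle$ is constant. Letting $q\to0$ shows that it equals $\langle a,\pt\rangle\ne0$.
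\end{proof}

\subsection{An upper bound}

\begin{lm}\label{lm:upper}
If $G_X=\ct e^{qf}$ for a Laurent polynomial $f$ in $k$ variables, then $\ell(X)\le k$.
\end{lm}

\begin{proof}
We may assume that $f$ is nonconstant. Let $\mathbb T=(\C^*)^k$, and let $\mathcal H$ be the top cohomology of
\[
 \bigl(\Omega^*(\mathbb T)\otimes\C(q),\ d+q\,df\wedge\bigr),
\]
with the connection $\partial_q+f$. The constant term of $e^{qf}$ times a top-degree form defines a horizontal functional on $\mathcal H$. It sends the invariant volume form to $G_X$. Hence the differential module generated by $G_X$ is a subquotient of $\mathcal H$.

We use two known results. First, the local system of solutions of $\mathcal H$ is rapid decay homology~\cite{Hi,FJ}. Its fiber at $q$ is $H_k(\mathbb T,f^{-1}(\lambda))$, for $|\lambda|$ large and $q\lambda<0$. Its monodromy around $q=0$ is thus the monodromy of $f$ at infinity, up to inversion. Second, for a family of smooth varieties over a curve, not necessarily proper, the local monodromy on $H_m$ has Jordan blocks of size at most $m+1$~\cite[Section~14]{Ka}.

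In the exact sequence
\[
 H_k(\mathbb T)\to H_k(\mathbb T,f^{-1}(\lambda))\to H_{k-1}(f^{-1}(\lambda)),
\]
the monodromy on the first term is trivial. So the Jordan blocks on the middle term have size at most $k+1$. A solution of degree $\ell$ in $\log q$ gives a block of size at least $\ell+1$.
\end{proof}

\subsection{Positive Laurent polynomials}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
Multiplication by $e^{cq}$ does not affect degrees in $\log q$. So we may work with the minimal operator $\cP$ of $\ct e^{qf}$. For $q<0$, put
\[
 I(q)=\int_{\R_{>0}^n}e^{qf}\,\frac{dx_1\cdots dx_n}{x_1\cdots x_n}.
\]
We claim that $\cP I=0$.

In logarithmic coordinates, $f$ is proper and has positive definite Hessian on $\R_{>0}^n$. It has a unique critical point $x^0$ there, the conifold point of~\cite{Ga}. Let $\lambda_0=f(x^0)$. On the compact torus $|z_i|=x_i^0$ we have $\operatorname{Re}f\le\lambda_0$. Equality holds exactly on the orbit of $x^0$ under the finite group fixing every monomial of $f$. Laplace's method gives
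\begin{align*}
 \ct e^{qf}&\sim C\,e^{\lambda_0q}q^{-n/2}\textstyle\sum_ma_mq^{-m}&&(q\to+\infty),\\
 I(q)&\sim C'e^{\lambda_0q}(-q)^{-n/2}\textstyle\sum_ma_mq^{-m}&&(q\to-\infty),
\end{align*}
with $C,C'\ne0$. The coefficients $a_m$ agree, because both series are the formal Gaussian expansion at $x^0$. Both expansions can be differentiated term by term. Hence $\cP$ annihilates the formal series, and $e^{-\lambda_0q}\,\cP I$ decays faster than every power of $q$ as $q\to-\infty$.

Write $I(q)=\int_{\lambda_0}^\infty e^{q\lambda}\varrho(\lambda)\,d\lambda$. The density $\varrho$ is analytic on $(\lambda_0,\infty)$. By the analytic Morse lemma, $(\lambda-\lambda_0)^{1-n/2}\varrho$ is analytic at $\lambda_0$. Normalize $\cP$ to be a polynomial in $q^{-1}$ and $\partial_q$. The operator $\partial_q$ multiplies the density by $\lambda$, and $-q^{-1}$ integrates it from $\lambda_0$. So $\cP I$ is the Laplace transform of a density with the same two properties. By Watson's lemma, its expansion at $\lambda_0$ vanishes. By analyticity it vanishes everywhere, which proves the claim.

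As $q\to0^-$, we have
\[
 I(q)\ge e^{-1}\operatorname{vol}\{f\le|q|^{-1}\}\ge C''\bigl|\log|q|\bigr|^n
\]
with $C''>0$. Therefore $I$ has degree $n$ in $\log q$.

Polynomials $f$ as in the statement are known for each class listed. See~\cite{Gi2} for toric Fano manifolds, \cite{Gi1,Pr} for complete intersections, \cite{MR} for Grassmannians, and~\cite{CCGK,Pr} for threefolds. For a product, add the polynomials of the factors in separate variables.
\end{proof}

\section{The topology of essential Lagrangians}\label{sec:topology}

\begin{proof}[Proof of Theorem~\ref{thm:topology}]
We may assume that $h$ is surjective on $\pi_1$. By Lemma~\ref{lm:central}, $W$ is a Laurent polynomial on a lattice $\Delta\cong\Z^k$. By Theorem~\ref{thm:trace}, $G_X=\ct e^{qW}$. So Lemma~\ref{lm:upper} gives $k\ge\ell(X)=n$.

The $n$-manifold $\widetilde Y/\Delta$ is homotopy equivalent to $T^k$. Hence $k=n$, and $\widetilde Y/\Delta$ is closed. Thus $\Delta$ has finite index in $G$.

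By Bieberbach's theorem, $G$ is the fundamental group of a Euclidean space form, with $\Delta$ acting by translations. A closed aspherical manifold with this fundamental group is homeomorphic to the space form. This follows from~\cite{FH} for $n\ge5$, from~\cite{FQ} for $n=4$, and from geometrization for $n\le3$.
\end{proof}

\begin{rem}
The origin is an interior point of the Newton polytope of $W$. Otherwise, $\ct e^{qW}$ would depend only on the restriction of $W$ to a proper face through the origin, or would equal one. Either case contradicts Lemma~\ref{lm:upper}.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:threefolds}]
An orientable three-manifold is spin. For a real Fano threefold, choose an anticanonical K\"ahler form reversed by conjugation. Doubling disks shows that each component of the real locus is monotone.

If $L$ has no aspherical prime summand, geometrization gives the second alternative. Otherwise, write $L=Y\#L_1$ with $Y$ aspherical, and collapse $L_1$. By Proposition~\ref{prop:examples} and Theorem~\ref{thm:topology}, $Y$ is Euclidean and $\Delta$ is nontrivial. So the support of the central element $\m$ contains a nontrivial element of $\pi_1(Y)*\pi_1(L_1)$ with finite conjugacy class. Since $\pi_1(Y)$ is infinite, this is possible only if $\pi_1(L_1)$ is trivial. Hence $L\cong Y$.
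\end{proof}

\section{Annuli and intersections}\label{sec:annuli}

Throughout this section, $X$ has maximal period.

\subsection{A twisted complex}

Let $\Delta$ be a lattice and $T=(\Delta\otimes\R)/\Delta$. For $\gamma\in\Delta$, let $\rho_\gamma$ be the sweep by the translations $\tau\gamma$, $\tau\in\bS$. For a closed manifold $M$ and $\gamma\ne0$, let $P^\gamma_*(M\times T)$ consist of the preimages of chains in $M\times(T/\R\gamma)$. Put $P^0_*=P_*$. Then $\rho_\gamma$ vanishes on $P^\gamma_*$, and $\rho_\beta$ maps $P_*^\gamma$ to $P_*^{\gamma+\beta}$.

For a Laurent polynomial $W=\sum n_\beta z^\beta$, define
\[
 C(M,W)=\bigoplus_{j\ge0,\ \gamma\in\Delta}q^jz^\gamma P^\gamma_*(M\times T),
 \qquad
 \delta=\partial+q\sum_\beta n_\beta z^\beta\rho_\beta .
\]
Sweeps anticommute, so $\delta^2=0$. Give $q$ degree $-2$. The filtration by powers of $q$ is then finite in each degree, and its associated graded differential is $\partial$. So Lemma~\ref{lm:chains} has three consequences.
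\begin{enumerate}
\item[(T1)] The product map $H_*(M)\otimes H_*(C(\pt,W))\to H_*(C(M,W))$ is an isomorphism.
\item[(T2)] Piecewise smooth chains form a quasi-isomorphic subcomplex.
\item[(T3)] Chains in general position with respect to a closed submanifold of $M$ form a quasi-isomorphic subcomplex.
\end{enumerate}

For a piecewise smooth chain $x$ in $T$, integration of constant forms defines $\av(x)\in\Lambda^*(\Delta\otimes\C)$. We have
\[
 \av(\partial x)=0,\qquad \av(\rho_\beta x)=\beta\wedge\av(x).
\]
Identify $\beta$ with the form $d\log z^\beta$ on the dual algebraic torus. Then $z^\gamma x\mapsto z^\gamma\av(x)$ sends piecewise smooth elements of $C(\pt,W)$ to \emph{closed} algebraic differential forms. It intertwines $\delta$ with $q\,dW\wedge$ and is compatible with products. We write $\bar\phi$ for the coefficient of the invariant volume form in $\av(\phi)$.

\subsection{The flat section as a constant term}

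Let $L$ be essential. By the proof of Theorem~\ref{thm:topology}, we may take $Y=\R^n/G$ to be Euclidean, with the finite cover $T=\R^n/\Delta$. Use the center of mass as barycenter.

Let $\cD_j^\gamma$ be the space of disks $v\in\cD_j$ together with a lift of $\gamma_v$ to a closed loop in $T$ of class $\gamma$. Let $\cm(v)\in T$ be the average over $[0,1]$ of a further lift to $\R^n$. Rotating $v$ by $\tau$ translates $\cm$ by $-\tau\gamma$. So the image of $\cD_j^\gamma$ under $(v(0),\cm)$ lies in $P^\gamma_*(X\times T)$. Summing these images with weights $q^jz^\gamma$ defines
\[
 \cM\in C(X,W).
\]
A Maslov two bubble of class $\beta\in\Delta$ at time $\sigma$ translates $\cm$ by $-\sigma\beta$. Bubbles of class $g\notin\Delta$ have total count $n_g=0$. So the proof of~\eqref{eq:bd} gives $\delta\cM=0$.

By (T1) and (T2), $\cM$ is homologous to $\sum_ic_i\times\phi_i$. Here the $c_i$ are smooth cycles representing a homogeneous basis of $H_*(X)$, and the $\phi_i$ are piecewise smooth cycles in $C(\pt,W)$. By parity, $\bar\phi_i=0$ if $c_i$ is odd-dimensional.

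\begin{lm}\label{lm:ct}
For $u=\pm1$, we have $(\deg h)\,J_u=\sum_i\ct\bigl(e^{uqW}\bar\phi_i\bigr)\,[c_i]$.
\end{lm}

\begin{proof}
For $g=(g_1,\dots,g_k)\in\Delta^k$, let $\theta_g:\bS^k\to T$ be the map $\sigma\mapsto-\sum\sigma_ig_i$. Define a map $\Lambda:C(M,W)\to P_*(M\times T)[[q]]$, linear over $\C[q]$, by
\[
 \Lambda(z^\gamma x)=\sum_{k\ge0}q^k\sum_{\gamma+g_1+\dots+g_k=0}n_{g_1}\cdots n_{g_k}\;\theta_g(\Xi_k)\cdot x .
\]
The dot is induced by the action of $T$. Under $\theta_g$, the operator $\rho$ becomes $\rho_\gamma$, which kills $x$. The operator $\epsilon$ becomes minus the sweep by the class of the new jump. So~\eqref{eq:Xi} gives $\partial\Lambda=\Lambda\delta$.

By construction, $\Lambda(\cM)$ is the preimage of $N$ in $X\times T$. By Proposition~\ref{prop:flat}, its $[T]$-coefficient is $(\deg h)J_u$. This coefficient also equals $\sum_i\deg\Lambda(\phi_i)\,[c_i]$.

We compute the degrees by $\av$. After summation over $g$, the $m$-dimensional part of $\Xi_k$ enters only through the coinvariants of $\Lambda^m\C^k$. These vanish for $m\ge2$. The zero-dimensional part has weight $u^k/k!$. Hence $\deg\Lambda(\phi)=\ct(e^{uqW}\bar\phi)$.
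\end{proof}

\subsection{The Cardy relation}

Let $L'$ be a second essential Lagrangian, and mark its data with primes. Use the same $J_0$ for both. Put
\[
 W^\dagger(z')=-W'(z'^{-1}).
\]
Substituting $z'^{-1}$ for $z'$ turns $\cM'$ and $\phi'_j$ into cycles $\cM^\dagger$ and $\phi_j^\dagger$ for the potential $W^\dagger$, because $\rho_{-\beta}=-\rho_\beta$. Lemma~\ref{lm:ct} with $u=-1$ becomes
\begin{equation}\label{eq:dagger}
 (\deg h')\,J_-=\sum_j\ct\bigl(e^{qW^\dagger}\bar\phi^\dagger_j\bigr)\,[c'_j].
\end{equation}

\begin{prop}[Cardy relation]\label{prop:cardy}
If $L\cap L'=\emptyset$, then the fiber product $\cM\times_X\cM^\dagger$ is a boundary in $C(\pt,W+W^\dagger)$.
\end{prop}

\begin{proof}
Consider pairs $(r,v)$, where $r>0$ and $v:\bS\times[0,r]\to X$ is holomorphic, with boundary on $L$ at $t=0$ and on $L'$ at $t=r$. The almost complex structure depends on $r$ and $t$, but not on $\sigma\in\bS$. It equals $J_L$ and $J_{L'}$ near the two boundary circles. As $r\to\infty$, it converges on the two halves to the structures defining $\cD$ and $\cD'$. Omit the maps that are invariant under a nontrivial rotation. The pairs of area $j$ form an oriented manifold of dimension $2j+1$.

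Give both boundary circles their boundary orientation. Choose lifts of their images to loops in $T$ and $T'$, of classes $\gamma$ and $\gamma'$. The two centers of mass define a map to $T\times T'$. A rotation of the annulus turns the two circles in opposite directions. So the image chain is invariant under translation along $(\gamma,-\gamma')$. Summing with weights $q^jz^\gamma z'^{-\gamma'}$ gives an element $\cA\in C(\pt,W+W^\dagger)$.

Since $L$ and $L'$ are disjoint, there are no constant annuli, and a bound on area bounds $r$ away from zero. By Appendix~\ref{app:moduli}, the remaining boundary strata of codimension one are of two kinds.

A Maslov two disk can bubble off either boundary circle. The effect on the centers of mass is the same as for $\cM$ and $\cM'$. So is the boundary orientation, which is local at the bubble. These strata are cancelled by the terms of $\delta$ involving $W$ and $W^\dagger$.

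As $r\to\infty$, the annulus degenerates to a pair of parametrized disks with a common center. This stratum carries the fiber product orientation, up to a sign depending only on $n$. Hence $\delta\cA=\pm\,\cM\times_X\cM^\dagger$.
\end{proof}

\subsection{Proof of the intersection theorem}

\begin{proof}[Proof of Theorem~\ref{thm:intersection}]
Suppose that $L\cap L'=\emptyset$. Choose the cycles $c_i$ transverse to the cycles $c'_j$, and put $g_{ij}=c_i\cdot c_j'$. Apply (T3) to the diagonal of $X\times X$. It shows that $\cM\times_X\cM^\dagger$ is homologous to $\sum\pm g_{ij}\,\phi_i\times\phi_j^\dagger$, with plus signs for even-dimensional cycles.

By Proposition~\ref{prop:cardy} and (T2), this sum is the boundary of a piecewise smooth element. Apply $\av$ and take the part of top degree. We obtain
\begin{equation}\label{eq:exact}
 \sum_{i,j}g_{ij}\,\bar\phi_i\,\bar\phi_j^\dagger\ \mathrm{vol}\wedge\mathrm{vol}'
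 =q\,d(W+W^\dagger)\wedge\eta
 =\bigl(d+q\,dW\wedge+\,q\,dW^\dagger\wedge\bigr)\eta
\end{equation}
for a closed algebraic form $\eta$ that is polynomial in $q$.

The functional $\psi\,\mathrm{vol}\mapsto\ct(e^{qW}\psi)$ takes values in $\C((q))$ and is $\C[q]$-linear. It vanishes on the image of $d+q\,dW\wedge$. The same is true for $W^\dagger$. Apply the tensor product of these two functionals to~\eqref{eq:exact}. By Lemma~\ref{lm:ct} and~\eqref{eq:dagger}, the contraction of $J_+$ and $J_-$ by the Poincar\'e pairing vanishes as a tensor:
\begin{equation}\label{eq:tensor}
 \langle J_+\otimes J_-\rangle=0\qquad\text{in }\C((q))\otimes_{\C(q)}\C((q)).
\end{equation}

Write $J_+=\sum_af_av_a$, where the $v_a$ form a basis of $V$. By minimality of $V$, the series $f_a$ are linearly independent over $\C(q)$. Equation~\eqref{eq:tensor} reads $\sum_af_a\otimes\langle v_a,J_-\rangle=0$. So $J_-$ is orthogonal to $V$, which contradicts Lemma~\ref{lm:V}.
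\end{proof}

\appendix

\section{Chains}\label{app:chains}

We use a variant of the classical complex of geometric chains. Say that a subset of a manifold $M$ has \emph{dimension at most $k$} if it is covered by countably many smooth images of manifolds of dimension at most $k$. For a compact set, this bounds the Hausdorff dimension and hence the covering dimension. Define
\[
 P_k(M)=\varinjlim H_k(A,B;\C).
\]
The limit is over compact pairs $B\subset A\subset M$ with $\dim A\le k$ and $\dim B\le k-1$. Homology here is dual to \v Cech cohomology, so $H_k(A,B)$ is the Borel--Moore homology of $A\setminus B$. The connecting homomorphism defines $\partial$. There are products, pushforwards by smooth maps, and preimages under oriented circle bundles.

Let $f:Q\to M$ be a smooth map from an oriented $k$-manifold, with relatively compact image. Suppose that its limit set $B$ has dimension at most $k-1$. Then $f$ is proper over $M\setminus B$, so it defines a chain $[Q]\in P_k(M)$. This chain is zero if the closure of the image has dimension less than $k$.

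Suppose further that $Q$ is the interior of a topological manifold with boundary, that $f$ extends continuously, and that $f$ is smooth on $\partial Q$. If the limit set of the extension has dimension at most $k-2$, then $\partial[Q]=[\partial Q]$. This is naturality of the connecting homomorphism.

Let $Z\subset M$ be a closed cooriented submanifold of codimension $c$. A chain is in \emph{general position} if it is carried by a pair with $\dim(A\cap Z)\le k-c$ and $\dim(B\cap Z)\le k-1-c$. On such chains, cap product with the Thom class defines intersection with $Z$. For transverse maps it agrees with the fiber product.

\begin{lm}\label{lm:chains}
The homology of $P_*(M)$ is $H_*(M;\C)$. The same holds for the subcomplex of piecewise smooth chains and for the subcomplex of chains in general position with respect to $Z$.
\end{lm}

\begin{proof}
A set of dimension at most $k-2$ has no homology in degree $k-1$. So, after enlarging $(A,B)$, a cycle lifts uniquely to $H_k(A)$. This defines a map to $H_k(M)$, and simplicial cycles show that it is onto.

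For a generic smooth triangulation, $A$ misses the dual skeleton of codimension $k+1$. Hence there is a piecewise smooth homotopy moving $A$ into the $k$-skeleton. Its track has dimension at most $k+1$. So every cycle is homologous in $P_*$ to a simplicial cycle, which proves injectivity.

The construction preserves piecewise smoothness. For the last assertion, take the triangulation transverse to $Z$, and perturb the homotopy at interior times. By Sard's theorem, its track meets $Z$ in the expected dimension.
\end{proof}

\section{Transversality and boundary strata}\label{app:moduli}

We use the standard compactness, gluing and orientation theorems for regular holomorphic curves~\cite{MS,FOOO}, as in monotone Floer theory~\cite{Sh}. Orientations come from the spin structures. Spheres and their gluing parameters carry complex orientations.

\subsection{Transversality}

Our almost complex structures must be invariant under rotation of the domain. This is analogous to translation invariance in Floer's equation, and the proof of~\cite[Theorem~4.3]{FHS} applies. It shows that a nonconstant solution on a disk or annulus falls into one of two cases.

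In the first case, there is an open dense set of points where $\partial_\sigma v\ne0$ and the value of $v$ is not repeated on the same rotation orbit. The almost complex structure can be varied freely at such points. So the universal moduli space is a manifold, and evaluation at any given point of the domain is a submersion.

In the second case, $v$ is invariant under a rotation of order $m>1$. If $m$ is maximal, $v$ covers a solution of the first kind for rescaled data, with $1/m$ times the area. We impose regularity for all these rescaled data as well. If $v$ has area $j$, the underlying solutions form a space whose dimension is smaller by $2j(1-1/m)\ge2$.

We first choose $J_0$, $J_L$ and $J_{L'}$, then the two paths, and then the data on annuli. Generically, all the spaces above are regular and all the fiber products we use are transverse. Constant disks are always regular. Maslov two bubbles are simple, and so are regular for generic $J_L$.

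\subsection{Disks}

A Gromov limit consists of a main component with bubble trees attached at boundary and interior points. The lifted boundary loops stay bounded and converge away from finitely many times. So the measures converge to that of the main component, with one jump for each boundary tree. The real lifts defining $e$ converge in the same way. The limiting point of $Y$ therefore depends only on the main component, on the times and classes of the boundary trees, and on the prescribed jumps. Interior spheres affect $e$ only by a rotation of the fiber, unless the center lies on them.

We now count the dimensions of images. A bubble tree of area $a$ lowers the dimension of the main component by $2a$. If it is attached at the boundary, its position restores one dimension. So boundary trees give codimension one only when there is exactly one tree and it has area one. No regularity is needed for larger trees.

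If the center lies on a tree of spheres, we retain only a chain of simple spheres joining it to the main component, as in~\cite[Chapter~6]{MS}. In $X\times Y$ this has codimension at least two. Equality requires a single simple sphere and no other degeneration. Passing to $S\times Y$ restores at most one dimension. This gives the second stratum in the proof of Proposition~\ref{prop:structure}.

Spheres elsewhere lower the dimension by at least two. In $S\times Y$, rotation of the fiber restores at most one dimension in total. The only remaining candidate for codimension one is thus a single sphere with $c_1=1$ attached at a point $w$ of the closed disk. Such a sphere is simple. Triples consisting of a main disk, a point $w$ and a $J_{|w|}$-sphere through its image have dimension at most $\dim\cD_{j-1}$. The triple and the prescribed jumps determine the point of $S\times Y$. So this stratum has codimension at least two.

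A multiply covered main component, or a combination of two degenerations, also gives codimension at least two.

\subsection{Annuli}

Since $X$ is simply connected, we can cap off both boundary loops of an annulus by disks. This shows that its area is half its Maslov index.

The centers of mass ignore sphere bubbles. So for finite $r$, the count above leaves only a single Maslov two disk on one of the boundary circles. As $r\to\infty$, the limit consists of two disks joined by a possibly empty chain of $J_0$-spheres, together with any further bubbles. The configurations with no spheres, no bubbles and no multiple covers form the fiber product in Proposition~\ref{prop:cardy}. All others have image of codimension at least two.

\end{document}
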